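\documentclass[12pt, a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,latexsym,theorem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{\noindent\emph{Proof.}}{\hfill$\square$\medskip}

\newcommand{\D}{\Delta}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}

\title{Classification and Volume of Solutions to Conformally Invariant Equations with Negative Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify all positive solutions of $\D^2u=-u^{-7}$ in $\R^3$, with no assumption of symmetry, growth or integrability. Every solution is convex, and its volume $\int_{\R^3}u^{-6}dx$ is at most the volume $\Lambda^*$ of the spherical solutions. Modulo translations, the non-spherical solutions correspond bijectively to the pairs $(A,\Lambda)$, where $A$ is a non-zero positive semidefinite matrix, which describes the growth at infinity, and $\Lambda\in(0,\Lambda^*)$ is the volume. We also show that among the equations
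$$\D^mu=\pm u^{\frac{n+2m}{n-2m}}\quad\text{in }\R^n,\quad u>0,\quad 2m>n\geq3,$$
this is the only one with a restriction on the volume: each of the others has radial solutions of every volume in $(0,\infty)$.
\end{abstract}

\section{Introduction to the problem}

Let $m,n$ be integers with $2m>n\geq 3$, and let $\sigma\in\{-1,1\}$. This paper is about classical solutions of
\begin{equation}\label{eq-main}
\D^mu=\sigma u^{\frac{n+2m}{n-2m}}\quad\text{in }\R^n,\quad u>0.
\end{equation}
Each solution defines a metric $u^{\frac4{n-2m}}|dx|^2$ of constant $Q$-curvature, with volume
$$\Lambda_u:=\int_{\R^n}u^{\frac{2n}{n-2m}}dx\in(0,\infty].$$
Translations and the dilations $u\mapsto\lambda^{\frac{n-2m}2}u(\lambda\,\cdot)$ preserve both the equation and the volume. For odd $n$, a round metric on $S^n$ provides a solution with $\sigma=(-1)^{\frac{n-1}2}$.

The case that has received most attention is
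\begin{equation}\label{eq-4th}
\D^2u=-\frac1{u^7}\quad\text{in }\R^3,\quad u>0.
\end{equation}
We call a solution of \eqref{eq-4th} \emph{spherical} if it is obtained by a translation and a dilation from
$$U_0(x)=\big(15^{-\frac12}+|x|^2\big)^{\frac12},\qquad\text{whose volume is}\quad\Lambda^*:=\frac{15^{3/4}\pi^2}{4}.$$
Solutions of exactly linear growth are spherical \cite{Choi-Xu,Li,Xu}. Radial solutions were analysed in \cite{DN,Guerra,MR}, and criteria for radial symmetry in terms of the behavior at infinity were given in \cite{GWZ,Nguyen}. Hyder and Wei \cite{HW2} constructed non-radial solutions. They also showed that a solution with $u^{-7}\in L^1(\R^3)$ is the sum of a potential of linear growth and a polynomial of degree at most two.

The problem of prescribing the volume was taken up by the same authors in \cite{HW1}, for $n=3$, $\sigma=-1$ and $m=2,3$. They proved that the volumes of the \emph{radial} solutions of \eqref{eq-4th} fill the interval $(0,\Lambda^*]$, whereas for $m=3$ every positive number occurs. Their upper bound relies on an ODE comparison, and they point out that the Pohozaev identity of \cite{HW2} does not give it for non-radial solutions.

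Our first result is that the bound holds for all solutions. Finiteness of the volume is part of the conclusion.

\begin{theorem}\label{thm-vol}
Every solution $u$ of \eqref{eq-4th} is strictly convex and satisfies $\Lambda_u\leq\Lambda^*$. Equality holds if and only if $u$ is spherical.
\end{theorem}

We can in fact list all the solutions. Let $\mathcal S$ be the set of symmetric positive semidefinite $3\times3$ matrices.

\begin{theorem}\label{thm-class}
For every solution $u$ of \eqref{eq-4th} there is a unique $A_u\in\mathcal S$ with
\begin{equation}\label{def-A}
u(x)=x\cdot A_ux+o(|x|^2)\quad\text{as }|x|\to\infty,
\end{equation}
and the following hold.
\begin{itemize}
\item[i)] $A_u=0$ if and only if $u$ is spherical.
\item[ii)] For every $A\in\mathcal S\setminus\{0\}$ and every $\Lambda\in(0,\Lambda^*)$ there is a solution with $A_u=A$ and $\Lambda_u=\Lambda$, and it is unique up to translations.
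\item[iii)] If $u$ attains its minimum at the origin and $R\in O(3)$, then $u\circ R=u$ if and only if $R^TA_uR=A_u$.
\end{itemize}
\end{theorem}

By Theorem \ref{thm-vol}, every solution appears in i) or in ii). Matrices of rank one and two are allowed in ii). By iii), every solution is symmetric about three mutually orthogonal planes, and it is radial about some point exactly when $A_u$ is a multiple of the identity.

In all the remaining cases of \eqref{eq-main} the volume is arbitrary.

\begin{theorem}\label{thm-large}
Let $2m>n\geq3$, $\sigma\in\{-1,1\}$ and $(n,m,\sigma)\neq(3,2,-1)$. Then each $\Lambda\in(0,\infty)$ is the volume of a radial solution of \eqref{eq-main}.
\end{theorem}

The case $(n,m,\sigma)=(3,3,-1)$ is \cite[Theorem 1.2]{HW1}. Existence without control of the volume is covered by \cite{NNPY}. For $n\leq2$ and $\sigma=-1$ there are no solutions, since $\D^{m-1}u$ would be positive and strictly superharmonic (see also \cite{NNPY}). So for $\sigma=-1$ the set of finite volumes is now known whenever $2m>n$. We do not treat $\sigma=1$ in dimensions one and two.

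These results may be compared with those for the Liouville equation $(-\D)^{\frac n2}u=(n-1)!e^{nu}$ with $e^{nu}\in L^1(\R^n)$. In dimension four the volume is at most that of the sphere \cite{Lin}, and any smaller volume can be prescribed together with a definite quadratic part \cite{WY}. In higher dimensions it is arbitrary \cite{HY,H,M}. Theorem \ref{thm-class} is a counterpart of the existence theorem of \cite{WY} which also gives uniqueness.

We close with a word on the proofs. The representation formula and the Pohozaev identity in Lemma \ref{repr} follow \cite{Choi-Xu,HW2}. The new point there is that convexity can be proved first and then forces integrability. The density $u^{-7}$ turns out to be a critical point of a free energy which is displacement convex in the sense of McCann \cite{McCann}. For $A_u=0$ this energy is associated with the reversed Hardy--Littlewood--Sobolev inequality of Dou and Zhu \cite{DZ}, and the uniqueness of its minimizers is proved in \cite{CDDFH}. Our key estimate, Lemma \ref{comp}, compares the volumes of two solutions by a transport argument in the style of \cite{CNV}. A related uniqueness theorem, for radial normal solutions of singular $Q$-curvature equations, appeared recently in \cite{LLWY}. In Theorem \ref{thm-large} the large volume is carried by a thin spherical shell, a possibility that already appears in Case 2 of the proof of \cite[Theorem 1.2]{HW1}.

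\medskip

\noindent\textbf{Notations} Integrals with no indicated domain are over $\R^3$. We put
$$I(f):=\frac1{8\pi}\iint|x-y|f(x)f(y)\,dxdy,\qquad E_A(f):=\int (x\cdot Ax)\,f(x)\,dx.$$
Radial functions are regarded as functions of $r=|x|$. The positive constants $c,C$ may change from line to line.

\section{Proof of the theorems}

We begin with the structure of an arbitrary solution of \eqref{eq-4th}. We say that $u$ is \emph{centered} if $\int xu^{-7}dx=0$.

\begin{lemma}\label{repr}
Let $u$ solve \eqref{eq-4th} and let $f:=u^{-7}$. Then $u$ is strictly convex, $u\geq c(1+|x|)$ for some $c>0$, and \eqref{def-A} holds for a unique $A=A_u\in\mathcal S$. In particular, a translate of $u$ is centered. If $u$ is centered, then for some $\gamma\in\R$
\begin{equation}\label{int-eq}
u(x)=\frac1{8\pi}\int|x-y|f(y)\,dy+x\cdot Ax+\gamma,
\end{equation}
and
\begin{equation}\label{poho}
\Lambda_u=I(f)+4E_A(f).
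\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1} Convexity.

As in \cite{Choi-Xu}, we have $\D u>0$. Indeed, let $\bar u$ be the spherical mean of $u$ about a point $x_0$. Then $\D\bar u$ is strictly decreasing in $r$. If $\D u(x_0)\leq0$, we would get $\D\bar u\leq-c$ for $r\geq1$, and so $\bar u\to-\infty$.

Thus $\D u$ is positive and superharmonic. By the Riesz decomposition theorem there is a constant $c_0\geq0$ such that
\begin{equation}\label{riesz}
\D u(x)=c_0+\frac1{4\pi}\int\frac{f(y)}{|x-y|}dy,\qquad\text{and in particular}\quad\int\frac{f(y)}{|y|}dy<\infty.
\end{equation}
For $y\neq0$ let $K(x,y):=|x-y|-|y|+\frac{x\cdot y}{|y|}$. This kernel is convex in $x$, and
$$0\leq K(x,y)\leq\min\Big\{2|x|,\frac{|x|^2}{2|y|}\Big\},$$
where the last bound comes from $2|y||x-y|\leq|x-y|^2+|y|^2$. By \eqref{riesz} and dominated convergence,
$$v(x):=\frac1{8\pi}\int K(x,y)f(y)\,dy$$
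is finite and $v(x)=o(|x|^2)$ at infinity. It is strictly convex, because $K(\cdot,y)$ is strictly convex on every line that misses $y$.

Since $\D_xK=2/|x-y|$, the function $u-v-\frac{c_0}6|x|^2$ is harmonic. It is bounded from below by $-C(1+|x|^2)$, so by the one-sided Liouville theorem it is a polynomial of degree at most two. Hence $u-v$ is the sum of a quadratic form $x\cdot Ax$ and an affine function. This gives \eqref{def-A}, and $u>0$ forces $A\in\mathcal S$. Therefore $u$ is strictly convex.

\medskip
\noindent\textbf{Step 2} Growth.

The closed convex set $\{u\leq u(0)+1\}$ contains a ball around the origin. If it were unbounded, it would contain a half-infinite solid cylinder. On this cylinder $f\geq(u(0)+1)^{-7}$, which makes $\int f/|y|\,dy$ diverge, against \eqref{riesz}. So the set is bounded, and convexity and positivity give $u\geq c(1+|x|)$. It follows that $\Lambda_u<\infty$ and $\int(1+|x|^2)f\,dx<\infty$.

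\medskip
\noindent\textbf{Step 3} The identities.

Let $u$ be centered. The three terms of $K$ can now be integrated separately, so \eqref{int-eq} holds with an additional term $b\cdot x$ on the right, for some $b\in\R^3$. In particular $|\nabla u|\leq C(1+|x|)$. Let $X$ be a Borel vector field with $\int|X|^2f\,dx<\infty$. Differentiating, and symmetrizing in $x$ and $y$, we find
\begin{equation}\label{test}
\begin{split}
\int\nabla u\cdot X\,f\,dx={}&\frac1{16\pi}\iint\frac{x-y}{|x-y|}\cdot\big(X(x)-X(y)\big)f(x)f(y)\,dxdy\\
&+\int(2Ax+b)\cdot X\,f\,dx.
\end{split}
\end{equation}
On the other hand $f\nabla u=-\frac16\nabla(u^{-6})$ and $u^{-6}=O(|x|^{-6})$. For $X=b$ the left-hand side of \eqref{test} vanishes, and the right-hand side is $|b|^2\int f\,dx$. Hence $b=0$. For $X=x$ we get $\frac12\Lambda_u=\frac12I(f)+2E_A(f)$, which is \eqref{poho}.
\end{proof}

The matrix $A_u$ is unchanged by translations. For $u^\lambda(x):=\lambda^{-\frac12}u(\lambda x)$ we have
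\begin{equation}\label{scaling}
A_{u^\lambda}=\lambda^{\frac32}A_u,\qquad\int(u^\lambda)^{-7}dx=\lambda^{\frac12}\int u^{-7}dx.
\end{equation}
We call a solution \emph{normalized} if it is centered and $\int u^{-7}dx=8\pi$. Every solution can be normalized by a translation and a dilation. A direct computation shows that $U_0$ is normalized.

The next lemma takes the place of the ODE comparison principle. We use the following theorem of Brenier \cite{Brenier} and McCann \cite{McCann}; see also \cite[Theorems 2.12 and 4.8]{Villani}. Let $f_1,f_2$ be positive integrable functions on $\R^3$ with the same integral and finite second moments. Then there is a convex function $\varphi:\R^3\to\R$ such that $T:=\nabla\varphi$ pushes $f_1dx$ forward to $f_2dx$. Its distributional Hessian is a positive semidefinite matrix of measures, which we write as $H\,dx+S$ with $S$ singular, and
\begin{equation}\label{MA}
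f_1=(f_2\circ T)\det H\quad\text{almost everywhere}.
\end{equation}

\begin{lemma}\label{comp}
Let $A\in\mathcal S$ and $t_1,t_2\geq0$. Let $u_1,u_2$ be normalized solutions of \eqref{eq-4th} with $A_{u_i}=t_iA$, and set $\alpha_i:=E_A(u_i^{-7})^{\frac12}$. Then
\begin{equation}\label{key}
\Lambda_{u_1}-\Lambda_{u_2}\geq3\alpha_2(t_2\alpha_2-t_1\alpha_1),
\end{equation}
with equality only if $u_1=u_2$. Moreover, if $t_1=t_2$ or if $\Lambda_{u_1}=\Lambda_{u_2}$, then $u_1=u_2$.
\end{lemma}

\begin{proof}
Let $f_i:=u_i^{-7}$, let $\varphi,T,H,S$ be as above, and put $J:=\det H$. Note that $\int|T|^2f_1dx=\int|x|^2f_2dx<\infty$. We estimate the finite quantity
$$\Theta:=\int\nabla u_1\cdot T\,f_1\,dx$$
from both sides. By \eqref{test} with $X=T$, the Cauchy--Schwarz inequality and \eqref{poho},
\begin{equation}\label{above}
\begin{split}
\Theta&\leq\frac1{16\pi}\iint|T(x)-T(y)|f_1(x)f_1(y)\,dxdy+2t_1\int Ax\cdot T\,f_1\,dx\\
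&\leq\frac12I(f_2)+2t_1\alpha_1\alpha_2
=\frac12\Lambda_{u_2}-2\alpha_2(t_2\alpha_2-t_1\alpha_1).
\end{split}
\end{equation}

For the lower bound, fix a radially non-increasing $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_1$, and let $\chi_R:=\chi(\cdot/R)$ for $R\geq1$. Testing the non-negative measure $\D\varphi$ with $\chi_Ru_1^{-6}$ gives
$$\int\chi_Ru_1^{-6}\,d(\D\varphi)=6\int\chi_R\nabla u_1\cdot T\,f_1\,dx-\int u_1\nabla\chi_R\cdot T\,f_1\,dx.$$
Since $u_1\leq C(1+|x|^2)$, the last integral is bounded in absolute value by $C\int_{|x|\geq R}|x||T|f_1dx$, which tends to $0$ as $R\to\infty$. Thus $6\Theta=\int u_1^{-6}d(\D\varphi)$. By the arithmetic-geometric mean inequality and the convexity of $s\mapsto s^{7/3}$,
\begin{equation}\label{amgm}
\operatorname{tr}H\geq3J^{\frac13}\geq7J^{\frac17}-4,
\end{equation}
and both inequalities are equalities only where $H=\mathrm{Id}$. Also, by \eqref{MA},
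$$\int u_1^{-6}J^{\frac17}dx=\int(f_2\circ T)^{-\frac17}f_1\,dx=\int f_2^{\frac67}dx=\Lambda_{u_2}.$$
Discarding $\operatorname{tr}S\geq0$, we arrive at
\begin{equation}\label{below}
6\Theta\geq7\Lambda_{u_2}-4\Lambda_{u_1}.
\end{equation}
Together, \eqref{above} and \eqref{below} give \eqref{key}.

Equality in \eqref{key} implies equality in \eqref{below}. Then $\operatorname{tr}S=0$, so $S=0$, and equality holds almost everywhere in \eqref{amgm}. So $D^2\varphi=\mathrm{Id}$ in the sense of distributions, and $T$ is a translation. As both solutions are centered, $T$ is the identity and $u_1=u_2$.

Finally, suppose that $u_1\neq u_2$, and let $d:=t_2\alpha_2-t_1\alpha_1$. Applying the strict form of \eqref{key} in both orders, we obtain
$$3\alpha_2d<\Lambda_{u_1}-\Lambda_{u_2}<3\alpha_1d.$$
If the volumes were equal, $d$ would be both negative and positive. If $t_1=t_2$, we would have $0<(\alpha_1-\alpha_2)d=-t_1(\alpha_1-\alpha_2)^2$. Both are impossible.
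\end{proof}

\noindent{\bf\emph{Proof of Theorem \ref{thm-vol}}} Convexity was shown in Lemma \ref{repr}. We may assume that $u$ is normalized. Lemma \ref{comp} with $A=A_u$, $(u_1,t_1)=(U_0,0)$ and $(u_2,t_2)=(u,1)$ gives
$$\Lambda^*-\Lambda_u\geq3E_{A_u}(u^{-7})\geq0,$$
and shows that $u=U_0$ if $\Lambda_u=\Lambda^*$.
\hfill$\square$

\bigskip

The bound $\Lambda_u\leq\Lambda^*$ can also be deduced from \eqref{poho} and the sharp inequality of \cite{DZ}. Lemma \ref{comp} is needed for uniqueness.

We turn to existence. Let $\mathcal X$ be the set of even functions $f\geq0$ on $\R^3$ with $\int f\,dx=8\pi$ and $\int|x|^2f\,dx<\infty$. For $f\in\mathcal X$ put
$$\mu(f):=\frac1{8\pi}\int|y|f(y)\,dy,\qquad V_f(x):=\frac1{8\pi}\int\big(|x-y|-|y|\big)f(y)\,dy.$$
The function $V_f$ is even, convex and $1$-Lipschitz, with $V_f(0)=0$. By Jensen's inequality $V_f+\mu(f)\geq|x|$. Hence
\begin{equation}\label{V-bounds}
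(|x|-\mu(f))_+\leq V_f(x)\leq|x|,\qquad I(f)\geq8\pi\mu(f).
\end{equation}
Given $A\in\mathcal S$, we define
$$w_{f,A}(x):=V_f(x)+x\cdot Ax+\kappa,$$
where $\kappa>0$ is chosen so that $\int w_{f,A}^{-7}dx=8\pi$. By \eqref{V-bounds}, this integral decreases continuously from $\infty$ to $0$ as $\kappa$ runs through $(0,\infty)$, so $\kappa$ exists and is unique. The same bounds show that $\kappa$ stays in a compact subset of $(0,\infty)$ as long as $\mu(f)+|A|$ is bounded. In that case the functions $w_{f,A}$ are locally uniformly bounded and Lipschitz, and $w_{f,A}\geq c(1+|x|)$ with a uniform $c>0$.

The Arzel\`a--Ascoli theorem and dominated convergence now give the following compactness property. If $\mu(f_k)+|A_k|$ is bounded, then a subsequence of $w_k:=w_{f_k,A_k}$ converges locally uniformly to a positive function $w$ with $w^{-7}\in\mathcal X$, and
\begin{equation}\label{compact}
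\int(1+|x|^2)\,|w_k^{-7}-w^{-7}|\,dx+\int|w_k^{-6}-w^{-6}|\,dx\to0.
\end{equation}
We shall also use H\"older's inequality in the form
\begin{equation}\label{holder}
\int f^{\frac67}dx\leq\Big(\int\omega f\,dx\Big)^{\frac67}\Big(\int\omega^{-6}dx\Big)^{\frac17}\quad\text{for a weight }\omega>0.
\end{equation}

\begin{lemma}\label{existence}
For every $A\in\mathcal S$ there is exactly one normalized solution $u$ of \eqref{eq-4th} with $A_u=A$. It is even, and $u=w_{f,A}$ with $f=u^{-7}$.
\end{lemma}

\begin{proof}
Uniqueness is contained in Lemma \ref{comp}. For existence we minimize
$$F(f):=\frac12I(f)+E_A(f)-\frac76\int f^{\frac67}dx$$
over $\mathcal X$. By \eqref{V-bounds}, and by \eqref{holder} with $\omega=1+|x|$,
\begin{equation}\label{coercive}
F(f)\geq4\pi\mu(f)-C(1+\mu(f))^{\frac67}.
\end{equation}

Let $f\in\mathcal X$ and $g:=w_{f,A}^{-7}\in\mathcal X$. We claim that $F(g)\leq F(f)$, with equality only if $f=g$ almost everywhere. The function $h:=f-g$ has integral zero, and $V_f+x\cdot Ax$ differs from $g^{-1/7}$ by a constant. Expanding $I(g)=I(f-h)$, we therefore get
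$$F(f)-F(g)=-\frac12I(h)+\int\Big(\frac76g^{\frac67}+g^{-\frac17}(f-g)-\frac76f^{\frac67}\Big)dx.$$
By strict concavity of $s\mapsto s^{6/7}$, the last integrand is non-negative and vanishes only where $f=g$. The inequality $I(h)\leq0$ is classical. Indeed, from
$$|x-y|=\frac1{2\pi}\int_{S^2}\int_\R\big(\mathbf 1_{\{x\cdot\theta>s\}}-\mathbf 1_{\{y\cdot\theta>s\}}\big)^2ds\,d\theta$$
and $\int h\,dx=0$ one obtains
$$I(h)=-\frac1{8\pi^2}\int_{S^2}\int_\R\Big(\int_{\{x\cdot\theta>s\}}h\,dx\Big)^2ds\,d\theta.$$
The claim follows.

By \eqref{coercive}, $F$ is bounded from below, and $\mu(f_k)$ is bounded along a minimizing sequence $(f_k)$. By the claim, $(w_{f_k,A}^{-7})$ is also a minimizing sequence, and by \eqref{compact} a subsequence of it converges to a minimizer $f\in\mathcal X$. Using the claim once more, we see that $f=u^{-7}$ with $u:=w_{f,A}$. Since $\D^2|x|=-8\pi\delta_0$, the positive and locally Lipschitz function $u$ solves \eqref{eq-4th} in the sense of distributions, and it is smooth by elliptic regularity. It is even and normalized, and $A_u=A$ by \eqref{V-bounds}.
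\end{proof}

\noindent{\bf\emph{Proof of Theorem \ref{thm-class}}} The expansion \eqref{def-A} was proved in Lemma \ref{repr}. Part i) follows from \eqref{scaling}, because $U_0$ is the only normalized solution with matrix $0$.

A normalized solution is even and strictly convex. So a solution is centered if and only if its minimum is at the origin, and in iii) we may assume that $u$ is normalized. Then $u\circ R$ is a normalized solution with matrix $R^TA_uR$, and iii) follows from Lemma \ref{existence}.

To prove ii), fix $A\in\mathcal S\setminus\{0\}$. Let $u_1,u_2$ be centered solutions with matrix $A$ and the same volume. Choose $\lambda_i>0$ so that $u_i^{\lambda_i}$ is normalized. These two solutions have matrices $\lambda_i^{3/2}A$ and equal volumes, so they coincide by Lemma \ref{comp}. As $A\neq0$, it follows that $\lambda_1=\lambda_2$, and hence $u_1=u_2$. This proves uniqueness.

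For $t\geq0$ let $v_t$ be the normalized solution with matrix $tA$, and let $f_t:=v_t^{-7}$. Then $v_0=U_0$. By \eqref{V-bounds}, \eqref{poho} and Theorem \ref{thm-vol},
\begin{equation}\label{apriori}
8\pi\mu(f_t)+4tE_A(f_t)\leq\Lambda_{v_t}\leq\Lambda^*.
\end{equation}
Suppose that $t_k\to t\in[0,\infty)$. By \eqref{apriori}, a subsequence of $v_{t_k}=w_{f_{t_k},t_kA}$ converges to some $w$ as in \eqref{compact}. In the limit $w=w_{f,tA}$ with $f=w^{-7}$. So $w$ is a normalized solution with matrix $tA$, that is, $w=v_t$. Hence $t\mapsto\Lambda_{v_t}$ is continuous on $[0,\infty)$.

Next, \eqref{holder} with $\omega=1+|x|+t\,x\cdot Ax$ and \eqref{apriori} yield
$$\Lambda_{v_t}\leq C\Big(\int\frac{dx}{(1+|x|+t\,x\cdot Ax)^6}\Big)^{\frac17}\xrightarrow{t\to\infty}0,$$
since $x\cdot Ax>0$ almost everywhere. Thus every $\Lambda\in(0,\Lambda^*)$ equals $\Lambda_{v_t}$ for some $t>0$. By \eqref{scaling}, the dilation of $v_t$ with $\lambda=t^{-2/3}$ has matrix $A$ and volume $\Lambda$.
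\hfill$\square$

\bigskip

It remains to prove Theorem \ref{thm-large}. Set $q:=\frac{2m+n}{2m-n}$, so that \eqref{eq-main} reads $\D^mu=\sigma u^{-q}$ and $\Lambda_u=\int_{\R^n}u^{1-q}dx$. For a continuous radial function $h$, the radial solution of $\D w=h$ in $\R^n$ with $w(0)=0$ is
$$Gh(r):=\int_0^rt^{1-n}\int_0^ts^{n-1}h(s)\,dsdt=\frac1{n-2}\int_0^r\Big(1-\frac{s^{n-2}}{r^{n-2}}\Big)sh(s)\,ds.$$
Let $h\geq0$. Since $1-\tau^{n-2}\leq(n-2)(1-\tau)$ on $[0,1]$, we have $rGh(r)\leq\int_0^r(r-s)sh(s)ds$. By iteration,
\begin{equation}\label{G-bound}
0\leq G^mh(r)\leq\frac1{(2m-1)!\,r}\int_0^r(r-s)^{2m-1}sh(s)\,ds,
\end{equation}
with equality on the right if $n=3$.

If $P$ is a polynomial in $r^2$ of degree at most $m-1$ with $P(0)>0$, then
\begin{equation}\label{volterra}
u=P+\sigma G^m(u^{-q})
\end{equation}
is the integral form of a radial initial value problem for \eqref{eq-main}. It has a unique local solution, which depends continuously on $P$. The solution can be continued as long as $u$ stays away from zero.

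For $m\geq3$ we take $P$ close to a large multiple of a polynomial that vanishes to high order on the unit sphere. Let $j\geq2$ be the even number in $\{m-2,m-1\}$. Then $n(j+1)>2m$: for odd $m$ we have $j+1=m$, and for even $m\geq4$ we have $n(m-1)\geq3m-3>2m$. Since $q-1=\frac{2n}{2m-n}$, it follows that
\begin{equation}\label{exponents}
j(q-1)>2,\qquad\text{and also}\quad(2m-2)(q-1)>n.
\end{equation}
For $\ve\in(0,1)$ we set
$$p_\ve(r):=(1-r^2)^j(1+r^2)^{m-1-j}+\ve^j.$$

\begin{lemma}\label{barrier}
Let $m\geq3$. There are $c,C_0>0$, depending only on $m$ and $n$, such that for all $\ve\in(0,1)$
$$c\,\ve^{1-j(q-1)}\leq\int_{\R^n}p_\ve^{1-q}dx<\infty,\qquad G^m(p_\ve^{-q})\leq C_0\,\ve^{1-jq}p_\ve\quad\text{on }[0,\infty).$$
\end{lemma}

\begin{proof}
Uniformly in $\ve$, the function $p_\ve$ is comparable to $(|1-r|+\ve)^j$ on $[0,2]$ and to $r^{2m-2}$ on $[2,\infty)$. In view of \eqref{exponents}, this gives
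\begin{equation}\label{p-int}
c\,\ve^{1-j(q-1)}\leq\int_0^\infty s^kp_\ve^{1-q}(s)\,ds\leq C\ve^{1-j(q-1)}\quad\text{for }k=1\text{ and }k=n-1.
\end{equation}
The case $k=n-1$ is the first assertion. Next, for $0\leq s\leq r$ we have
\begin{equation}\label{kernel}
(r-s)^{2m-2}\leq C\big(p_\ve(r)+p_\ve(s)\big)\leq2C\ve^{-j}p_\ve(r)p_\ve(s).
\end{equation}
For $r\geq2$ the first inequality holds because $r^{2m-2}\leq Cp_\ve(r)$. For $r\leq2$ it follows from $(r-s)^{2m-2}\leq C(r-s)^j\leq C(|1-r|^j+|1-s|^j)$. The second inequality uses $p_\ve\geq\ve^j$. By \eqref{G-bound} and \eqref{kernel},
$$G^m(p_\ve^{-q})(r)\leq\int_0^r(r-s)^{2m-2}sp_\ve^{-q}(s)\,ds\leq C\ve^{-j}p_\ve(r)\int_0^\infty sp_\ve^{1-q}(s)\,ds.$$
Now \eqref{p-int} with $k=1$ gives the second assertion.
\end{proof}

\noindent{\bf\emph{Proof of Theorem \ref{thm-large}}} Since $2m>n\geq3$, there are two cases.

\medskip
\noindent\textbf{Case 1} $m\geq3$.

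Fix $\ve\in(0,1)$ and define $L>0$ by $L^{q+1}=2^{q+2}C_0\,\ve^{1-jq}$. For $t\geq0$ let $u_t$ solve \eqref{volterra} with $P=P_t:=Lp_\ve+t$. On any interval $[0,R)$ on which $u_t\geq\frac12P_t$, Lemma \ref{barrier} gives
$$|u_t-P_t|\leq2^qL^{-q}G^m(p_\ve^{-q})\leq\frac14Lp_\ve\leq\frac14P_t.$$
Since $u_t(0)=P_t(0)$, a continuity argument shows that $u_t$ is entire and
$$\frac34P_t\leq u_t\leq\frac54P_t\quad\text{on }[0,\infty).$$
In particular $u_t^{1-q}\leq(\frac34Lp_\ve)^{1-q}\in L^1(\R^n)$. By dominated convergence, $t\mapsto\Lambda_{u_t}$ is continuous on $[0,\infty)$ and tends to $0$ as $t\to\infty$. So every number in $(0,\Lambda_{u_0}]$ is the volume of a radial solution. Finally,
$$\Lambda_{u_0}\geq cL^{1-q}\ve^{1-j(q-1)}\geq c\,\ve^{\frac{2-j(q-1)}{q+1}}\xrightarrow{\ve\to0}\infty$$
by \eqref{exponents}.

\medskip
\noindent\textbf{Case 2} $(n,m,\sigma)=(3,2,1)$.

For $(a,b)\in(0,\infty)\times\R$ let $u$ solve $u=a+br^2+G^2(u^{-7})$. The function $u-br^2$ is increasing. If the maximal interval of existence were $[0,R)$ with $R<\infty$, we would have $u(r)\to0$ as $r\to R$, and therefore $u(r)\leq C(R-r)$. The equality in \eqref{G-bound} would then give $G^2(u^{-7})(r)\to\infty$ as $r\to R$, a contradiction. So $u$ is entire.

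The increasing function $\D u$ is eventually positive. Otherwise $u\leq a$, so that $\D^2u\geq a^{-7}$ and $\D u\to\infty$. Hence there is $r_1$ with $\D u(r_1)>0$ and $u'(r_1)>0$. These inequalities persist under small changes of $(a,b)$, and they imply $u\geq c(1+r^2)$ with $c$ locally uniform in $(a,b)$. Thus $\Lambda_u$ is a finite continuous function on the connected set $(0,\infty)\times\R$. For $a=b=L$ we have $u\geq L(1+r^2)$, so $\Lambda_u\to0$ as $L\to\infty$.

It remains to show that $\Lambda_u$ is unbounded. Take $a=-b=L$ with $L$ large, and let $\eta:=\min_{[0,2]}u=u(r_0)$. On $[0,2]$ we have $u\geq L(1-r^2)$ and $u'\geq-4L$. From $u(2)>0$ we get
$$3L<G^2(u^{-7})(2)\leq C\int_0^2u^{-7}ds.$$
Since $u\geq\frac34L$ on $[0,\frac12]$, for large $L$ this yields
$$L\leq C\int_{1/2}^2u^{-7}ds\leq C\min\{\eta^{-7},\eta^{-1}\Lambda_u\}.$$
In particular, for large $L$ we have $\eta\leq1$, and hence $r_0\geq\frac34$. On the interval $[r_0-\frac\eta{4L},r_0]\subset[\frac12,2]$ we have $u\leq2\eta$. Therefore
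$$\Lambda_u\geq\frac c{L\eta^5}\geq\frac{cL^4}{\Lambda_u^5},$$
and so $\Lambda_u\geq cL^{2/3}\to\infty$ as $L\to\infty$.
\hfill$\square$

\end{document}
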